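\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Con}{Open Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Counting Minimal Two-Spheres: Solvable Summands and the Sharpness of the Sacks--Uhlenbeck Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} {\it We determine the least number of branched minimal two-spheres that a Riemannian metric can have on any closed orientable three-manifold whose fundamental group is torsion free and not free. If the manifold is not prime and has a flat, Nil or Sol summand, then {\bf every} metric has infinitely many minimal spheres, each of least area in its homotopy class. Otherwise the least number is the number of prime summands minus one. In particular the genus zero version of Yau's conjecture fails on some manifolds with $\pi_2\ne0$, even for an open set of metrics. We also construct closed four-manifolds containing exactly one minimal sphere.}

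\medskip

\noindent{\bf Math. Class. 53A10, 53C42, 58E20, 57K30}

\section{Introduction}

The existence theory for minimal two-spheres has long been guided by that for closed geodesics. Its founding result is the theorem of Sacks and Uhlenbeck \cite{SU}: a closed Riemannian manifold whose universal cover is not contractible contains a branched minimal two-sphere. As for geodesics, the next question is how many there are. The answer cannot be read off from the number of critical points of the energy, since one sphere produces infinitely many of them through its branched coverings.

When the genus is not prescribed, the question is Yau's conjecture \cite{Yau} that every closed Riemannian three-manifold contains infinitely many closed minimal surfaces. It was proved by Song \cite{So}, building on work of Marques and Neves \cite{MN}. In every dimension at least four, a recent preprint \cite{HC} obtains two closed branched minimal surfaces with distinct images. It is natural to ask whether such statements survive in genus zero:

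\medskip

{\it Does every closed Riemannian manifold of dimension at least three with non-contractible universal cover contain infinitely many minimal two-spheres, or at least two?}

\medskip

The lower bounds known for arbitrary metrics on three-manifolds are finite. Meeks and Yau \cite{MY} found a finite disjoint system of least area spheres and projective planes generating $\pi_2$ as a $\pi_1$-module. On $S^3$, Wang and Zhou \cite{WZ} found two embedded minimal spheres, and the preprint \cite{Four} raises this number to four. Infinite families are known for specially constructed metrics, for instance those of Hass, Norbury and Rubinstein \cite{HNR} and of Kramer \cite{Kr}.

In this work we show that the answer to the question is negative, and that in dimension three the count is governed by the geometry of the prime summands. Let $\nn(M,g)$ be the number of distinct images of branched minimal two-spheres in $(M,g)$, and let $\nn(M)$ be its minimum over all smooth metrics $g$. Consider
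\begin{equation}\label{dec}
M=N_1\,\#\cdots\#\,N_k\ \#\ l\,(S^2\times S^1)\ \#\ m\,\R P^3,\qquad k\ge1,\quad l,m\ge0,
\end{equation}
where the $N_i$ are closed, orientable and aspherical. Every closed orientable three-manifold whose fundamental group is torsion free and not free has this form, with $m=0$. Call $N_i$ {\it solvable} if it is modelled on Euclidean, Nil or Sol geometry. Our main result, theorem~\ref{th-main}, is the formula
\begin{equation}\label{formula}
\nn(M)=\begin{cases}
\ \infty & \mbox{if $M$ is not prime and some $N_i$ is solvable,}\\[1mm]
\ k+l+m-1&\mbox{otherwise.}
\end{cases}
\end{equation}
Thus every metric on $T^3\#T^3$ has infinitely many minimal spheres, while the connected sum of two hyperbolic manifolds has a metric with exactly one. In both cases $\pi_2$ is generated by a single sphere. We do not determine $\nn(S^3)$. The three-manifolds that remain open are listed at the end of section IV.

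Section II contains two elementary examples that are used later. In section III we prove the first line of (\ref{formula}) by solving a sequence of minimization problems, each designed to exclude the solutions of the preceding ones. In section IV we prove the second line. The main point there is that a periodic array of small balls cannot hold a large compact minimal surface in a non-solvable geometry. We then treat nearby metrics and dimension four. The appendix contains a unique continuation lemma.

\section{Two Elementary Examples.}

A {\it minimal surface} is a non-constant smooth weakly conformal harmonic map $u$ from a compact connected Riemann surface $\Sigma$, possibly with boundary. Its interior branch points are isolated. It is a {\it minimal sphere} if $\Sigma=S^2$. Since we count images, a minimal projective plane counts as one minimal sphere.

A smooth function $f$ is {\it 2-convex} if $\tr_\Pi\nabla^2f\ge0$ for every tangent 2-plane $\Pi$, and {\it strictly 2-convex} if this trace is always positive. Away from the branch points of a minimal surface with tangent plane $\Pi$,
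\[
\Delta(f\circ u)=\tfrac12\,|du|^2\ \tr_\Pi\nabla^2f .
\]
Hence $f\circ u$ is subharmonic when $f$ is 2-convex, and it is constant near any interior local maximum. When $f$ is strictly 2-convex, $f\circ u$ has no interior local maximum.

\subsection{The Solvable Geometries.}\label{ss-solv}

\begin{Lm}\label{lm-exp}
Let $b$ be a smooth function on a Riemannian three-manifold such that $|\nabla b|=1$ and $|\nabla^2b|\le\Lambda$, where $\Lambda>0$. Then for every 2-plane $\Pi$
\[
\tr_\Pi\nabla^2e^{\Lambda b}\ \ge\ \Lambda\, e^{\Lambda b}\,\Delta b .
\]
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-exp}.} Let $\nu$ be a unit normal to $\Pi$ and put $s=1-\langle\nu,\nabla b\rangle^2$. The left hand side equals $\Lambda e^{\Lambda b}(\Delta b-\nabla^2b(\nu,\nu)+\Lambda s)$. Since $\nabla^2b(\nabla b,\cdot)=0$, we have $\nabla^2b(\nu,\nu)\le\Lambda s$.\hfill$\Box$

\medskip

We shall also use the following remark.
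\begin{equation}\label{plane}
\mbox{\it No closed minimal surface lies in a smooth surface diffeomorphic to $\R^2$.}
\end{equation}
Indeed it would give a non-constant holomorphic or antiholomorphic map from a closed Riemann surface to the plane or the disc.

For a real $2\times2$ matrix $A$ of trace zero, let $G_A$ be $\R^2\times\R$ with the homogeneous metric
\begin{equation}\label{GA}
|e^{-tA}dx|^2+dt^2 .
\end{equation}
Euclidean, Nil and Sol geometry are obtained by taking $A$ zero, non-zero nilpotent, and $\operatorname{diag}(1,-1)$ respectively (see \cite{Sc}). The volume element is $dx\,dt$, and the area element of each plane $\{t=c\}$ is $dx$. The function $t$ is therefore harmonic. It has unit gradient and bounded Hessian. By lemma~\ref{lm-exp}, it is constant on any closed minimal surface in $G_A$, and this is excluded by (\ref{plane}). Since spheres lift to the universal cover, $\nn(N)=0$ for every solvable $N$.

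\subsection{Necks Containing a Single Minimal Sphere.}\label{ss-neck}

Let $z$ be a point of a Riemannian manifold $(N,h)$ of dimension $n=3$ or $4$. In polar coordinates at $z$ we write $h=dr^2+h_r$. Take $\rho$ so small that $\partial_rh_r>0$ for $0<r\le\rho$, and let $0<\ep<\rho$. For $a>0$ put
\[
q_r=a^2(1+r^2)\,g_{S^2}\quad(n=3),\qquad q_r=a^2(1+r^2)\,g_H+a^2\tanh^2(r/a)\,\theta^2\quad(n=4).
\]
Here $g_{S^3}=g_H+\theta^2$ is the splitting of the round metric into its horizontal and vertical parts for the Hopf fibration. Let $\chi(r)$ be smooth and non-decreasing, equal to $0$ on $[0,\ep/3]$ and to $1$ on $[2\ep/3,\rho]$. We replace $B_\rho(z)$ by $[0,\rho)\times S^{n-1}$ with the metric
\[
dr^2+k_r,\qquad k_r=(1-\chi)\,q_r+\chi\,h_r .
\]
For $a$ small we have $q_r\le h_r$ on $[\ep/3,2\ep/3]$. Consequently $\partial_rk_r>0$ for all $r>0$.

We close up the boundary $\{r=0\}$ in one of three ways.
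\begin{itemize}
\item[i)] For $n=3$, glue two such boundaries, made with the same $a$, by an orientation reversing isometry. This forms a connected sum or adds a summand $S^2\times S^1$.
\item[ii)] For $n=3$, identify antipodal points. This adds a summand $\R P^3$.
\item[iii)] For $n=4$, collapse the Hopf fibres. This adds a summand ${\mathbb C}P^2$, with either orientation.
\end{itemize}
The resulting metric is smooth and equals $h$ for $r\ge\ep$. We call $\{r<\rho\}$ a {\it neck} and $\{r=0\}$ its {\it core}. The core is a totally geodesic sphere or projective plane. The next argument is the usual convexity proof of uniqueness for a zero section (compare \cite{TW}).

\begin{Lm}\label{lm-neck}
The image of a minimal sphere contained in a neck is the core.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-neck}.} The function $r^2$ is smooth on the neck. Its Hessian $2\,dr^2+r\,\partial_rk_r$ is positive definite where $r>0$. Hence $r\circ u$ cannot have a positive maximum. So $u$ is a non-constant weakly conformal map into the core, and it is onto.\hfill$\Box$

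\section{A Hierarchy of Minimizing Spheres in the Presence of a Solvable Summand.}

The goal of this section is the following theorem, in which $Y$ may be a point.

\begin{Th}\label{th-inf}{\bf[Infinitely many spheres.]}
Let $M=N\#M'$ be a closed orientable three-manifold with $N$ solvable and $M'\ne S^3$. Let $Y$ be a closed connected manifold. Every smooth metric on $X=M\times Y$ has infinitely many minimal spheres with distinct images, each of least area in its free homotopy class.
\end{Th}

\subsection{A Volume for Spherical Classes.}

Write $N_0=N\setminus B\subset M$, where $B$ is an open coordinate unit ball, and let $\Gamma=\pi_1(N)$. Fix a component $P$ of the preimage of $N_0$ in the universal cover $\wt M$. Since $\Gamma$ injects in $\pi_1(M)$,
\[
P\simeq\wt N\setminus\bigcup_{\gamma\in\Gamma}\gamma\wt B .
\]
Let $S_\gamma=\partial(\gamma\wt B)$ be the boundary spheres of $P$, oriented as boundaries of the removed balls. We want to count how many of them a given sphere encloses.

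\begin{Lm}\label{lm-vol}
There is a homomorphism $\omega:H_2(\wt M;\Z)\to\Z$ such that $\omega([S_\gamma])=1$ for every $\gamma\in\Gamma$, and such that
\begin{equation}\label{orbit}
\sup_{\sigma\in\pi_1(M)}|\omega(\sigma a)|<\infty\qquad\mbox{for every }a\in H_2(\wt M;\Z).
\end{equation}
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-vol}.} Each $S_\gamma$ separates the simply connected manifold $\wt M$. Let $Q_\gamma$ be its closed side away from $P$. These sets are pairwise disjoint. By the Poincar\'e conjecture $\pi_1(M')\ne1$, so $Q_\gamma$ contains another component of the preimage of $N_0$. In particular $Q_\gamma$ is not compact.

Choose a proper oriented line $\ell_\gamma$ made of a ray in $Q_\gamma$ and a ray in $P$. We require that it meets $\partial P$ only once, at a point where it crosses $S_\gamma$ positively. Using intersection numbers, put
\begin{equation}\label{omega}
\omega(a)=\sum_{\gamma\in\Gamma}a\cdot\ell_\gamma .
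\end{equation}

To see that this makes sense, complete $\partial N_0$ by finitely many disjoint spheres in $M\setminus N_0$ to a system that cuts $M$ into punctured irreducible manifolds. The lifts of these spheres generate $H_2(\wt M;\Z)$. Indeed, by the Mayer--Vietoris sequence this group is generated by the second homology of the lifted pieces. The second homology of a lifted piece is in turn generated by its boundary spheres, because an orientable irreducible three-manifold has $\pi_2=0$.

Each lift $S$ of a sphere of the system lies in a single $Q_\gamma$. It is disjoint from $\ell_{\gamma'}$ for $\gamma'\ne\gamma$. Since $S$ is embedded and separating, $|[S]\cdot\ell_\gamma|\le1$. Thus the sum (\ref{omega}) is always finite, and $|\omega([S])|\le1$ for every lift $S$. The lifts are permuted by $\pi_1(M)$, which gives (\ref{orbit}). Finally $\omega([S_\gamma])=1$ by construction.\hfill$\Box$

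\medskip

Fix a metric on $X$. We pull $\omega$ back by the projection $\wt X\to\wt M$, and obtain a homomorphism on $\pi_2(X)=H_2(\wt X;\Z)$ which is bounded on each $\pi_1(X)$-orbit. For $u:S^2\to\wt X$ we write $\omega(u)=\omega(u_*[S^2])$.

\begin{Lm}\label{lm-small}
For every $D>0$ there is $C(D)>0$ such that $|\omega(u)|\le C(D)\Area(u)$ for every smooth $u:S^2\to\wt X$ whose image has diameter at most $D$.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-small}.} There is a compact smooth domain $U\subset\wt X$ such that every such map can be written $u=\sigma v$, with $\sigma\in\pi_1(X)$ and $v(S^2)\subset U$. Let $a_1,\dots,a_p$ be a basis of $H_2(U;\Z)$ modulo torsion, and let $\theta_1,\dots,\theta_p$ be closed 2-forms on $U$ dual to it. Then
\[
\omega(u)=\sum_{i=1}^p\omega(\sigma a_i)\int_{S^2}v^*\theta_i .
\]
The first factors are bounded independently of $\sigma$, and the integrals are bounded by $\|\theta_i\|_\infty\Area(u)$.\hfill$\Box$

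\medskip

Solvability enters only in the next lemma, which shows that the restriction on the diameter is needed.

\begin{Lm}\label{lm-large}
For every $L>0$ there is a Lipschitz map $u:S^2\to\wt X$ with $\omega(u)>L\Area(u)$.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-large}.} We construct $u$ with values in $P\times\{y\}$ for a fixed $y\in\wt Y$. All metrics on $N_0$ are comparable, so we may measure areas in $\wt N=G_A$ with the metric (\ref{GA}). Let $d$ be the diameter of $N$. For $T>d$ and $R$ large, consider the topological ball
\[
K=\{(x,t)\ ;\ |x|\le R,\ |t|\le T\}.
\]
With constants $C_T$ that do not depend on $R$,
\begin{equation}\label{areaK}
\Area(\partial K)\le2\pi R^2+C_TR .
\end{equation}
A path of length at most $d$ starting in $K'=\{|x|<R-C_T,\ |t|<T-d\}$ stays in $K$, if $C_T$ is large enough. Hence, for any $\Gamma$-orbit, $K'$ is covered by the Dirichlet cells whose centres lie in $K$. Every orbit therefore has at least
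\begin{equation}\label{countK}
\frac{2\pi(R-C_T)^2\,(T-d)}{\operatorname{Vol}(N)}
\end{equation}
points in $K$.

We push $\partial K$ into $P$ by the averaging argument of Federer and Fleming \cite{FF}. For $p\in\frac12B$, let $\varphi_p:N\setminus\{p\}\to N_0$ be the radial retraction from $p$, and let $\wt\varphi_p$ be its lift. On $B$ we have $|d\varphi_p(x)|\le C/|x-p|$, and $|x-p|^{-2}$ is locally integrable in three dimensions. For almost every $p$ the sphere $\partial K$ avoids the lifts of $p$. By Fubini's theorem we can choose such a $p$ for which $u=\wt\varphi_p|_{\partial K}$ satisfies
\[
\Area(u)\le C\Area(\partial K),
\]
with $C$ independent of $R$ and $T$.

The class of $u$ is the sum of the $[S_\gamma]$ over those $\gamma$ for which the lift of $p$ in $\gamma\wt B$ lies in $K$. So $\omega(u)$ is at least (\ref{countK}). Combining this with (\ref{areaK}), and taking $R$ large in terms of $T$, we get $\omega(u)\ge c\,(T-d)\Area(u)$ with $c>0$ independent of $T$. It remains to take $T$ large.\hfill$\Box$

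\subsection{The Successive Minimization Problems.}

For $a\in\pi_2(X)$ let $|a|$ be the infimum of the areas of the maps $S^2\to\wt X$ representing $a$. By the uniformization theorem, it is also the infimum of their energies $\frac12\int|du|^2$. We use two results of Sacks and Uhlenbeck (\cite{SU}, sections 3 and 5).
\begin{itemize}
\item[(SU1)] There is $\ep_0>0$ such that $|a|\ge\ep_0$ for all $a\ne0$.
\item[(SU2)] If $a\ne0$ and $|a|$ is not attained by a minimal sphere, then for every $\delta>0$ there are non-zero classes $a_1,a_2$ with $a=a_1+a_2$ and $|a_1|+|a_2|<|a|+\delta$.
\end{itemize}
For $L>0$ we introduce
\[
{\mathcal A}(L)=\{a\in\pi_2(X)\ ;\ \omega(a)>L\,|a|\},\qquad {\mathcal W}(L)=\inf_{a\in{\mathcal A}(L)}|a| .
\]
The set ${\mathcal A}(L)$ does not contain $0$, and it is non-empty by lemma~\ref{lm-large}.

\begin{Lm}\label{lm-att}
Every ${\mathcal A}(L)$ contains a class $a$ for which $|a|$ is attained by a minimal sphere.
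\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-att}.} Take $a\in{\mathcal A}(L)$ with $|a|<{\mathcal W}(L)+\ep_0/2$, and suppose that $|a|$ is not attained. Choose $0<\delta<\ep_0/2$ such that $\omega(a)>L(|a|+\delta)$, and split $a$ by (SU2). Then
\[
\omega(a_1)+\omega(a_2)>L\,(|a_1|+|a_2|),
\]
so one of the two classes, say $a_1$, lies in ${\mathcal A}(L)$. But (SU1) gives $|a_1|<|a|+\delta-\ep_0<{\mathcal W}(L)$, which is a contradiction.\hfill$\Box$

\medskip

We now let the solutions already found determine the next problem. This principle appears in the successive minimizations of \cite{MY}, and for minmax problems in \cite{Riv}. The process in \cite{MY} stops once $\pi_2$ has been generated. Here it does not stop.

\medskip

\noindent{\bf Proof of theorem~\ref{th-inf}.} Put $D_0=0$. Given $D_{j-1}$, apply lemma~\ref{lm-att} with $L=C(D_{j-1}+1)$. We obtain a minimal sphere $u_j:S^2\to\wt X$, of least area in its class, with
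\[
\omega(u_j)>C(D_{j-1}+1)\,\Area(u_j).
\]
By lemma~\ref{lm-small}, the diameter $D_j$ of its image exceeds $D_{j-1}+1$. So no two of these images differ by a deck transformation. By lemma~\ref{lm-image} in the appendix, the projections of the $u_j$ to $X$ have pairwise distinct images. Each projection has least area in its free homotopy class, since homotopies lift to $\wt X$.\hfill$\Box$

\section{Metrics with Finitely Many Minimal Spheres.}

We shall join the aspherical summands by the necks of subsection~\ref{ss-neck}. In view of lemma~\ref{lm-neck}, the task is to exclude minimal spheres that are not contained in one neck. We have no bound on their area or on the number of necks they visit. Theorem~\ref{th-inf} shows that they exist when a summand is flat, however small the necks are.

\subsection{Small Balls Cannot Hold a Minimal Surface.}

Let $(N,h)$ be a closed Riemannian manifold, $Z\subset N$ a finite set, and $\wt Z$ its preimage in $\wt N$. We write $B_\rho(\wt Z)$ for the union of the balls of radius $\rho$ centred on $\wt Z$. We say that $(N,h,Z)$ {\it has barriers} if there are $\rho,L,\kappa>0$ with the following property.

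\begin{itemize}
\item[(B)] Let $0<\ep<\rho$, and let $u:\Sigma\to\wt N$ be a minimal surface with $u(\partial\Sigma)\subset\overline B_\ep(\wt Z)$, where $\partial\Sigma$ may be empty. Then there are $z\in\wt Z$ and a smooth function $f$ on $\overline B_\rho(z)$, with $|\nabla f|\le L$ and $\tr_\Pi\nabla^2f\ge\kappa$ for all $\Pi$, whose maximum on $u(\Sigma)\cap\overline B_\rho(z)$ is attained at a point of $\overline B_\ep(z)$.
\end{itemize}
This property persists when $\rho$ is decreased.

The next proposition is a quantitative form of the removability of points for the two-dimensional maximum principle. For logarithmic barriers in this setting see \cite{HL}.

\begin{Prop}\label{pr-conf}{\bf[Confinement.]}
Suppose that $(N,h,Z)$ has barriers. For every sufficiently small $\rho$ there is $\ep_1\in(0,\rho)$ such that, for $\ep\le\ep_1$, every minimal surface in $\wt N$ whose boundary lies in $\overline B_\ep(\wt Z)$ is contained in $B_\rho(\wt Z)$.
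\end{Prop}
\noindent{\bf Proof of proposition~\ref{pr-conf}.} Let $r$ be the distance from a point of $\wt Z$, and put
\[
\psi(r)=\log(r/\rho)+r-\rho .
\]
This function is increasing and vanishes at $r=\rho$. Its Hessian has the eigenvalue $-r^{-2}$ in the radial direction. Its other eigenvalues are $r^{-2}+r^{-1}+O(1)$. For small $\rho$ we may therefore assume that the closed $\rho$-balls centred on $\wt Z$ are disjoint, that $\psi$ is 2-convex for $0<r\le\rho$, and that $\nabla^2r^2\le3h$ there.

Put $\eta=\kappa\rho^2/12$. Choose $s\in(0,\rho)$, then $\delta$, then $\ep_1\in(0,s)$, such that
\[
Ls+\frac{\kappa s^2}{12}\le\frac\eta4,\qquad \delta=\frac{\eta}{4|\psi(s)|},\qquad L\ep_1<\frac\eta2,\qquad\delta\,\psi(\ep_1)\le-\eta .
\]

Suppose that $u$ is a counterexample for some $\ep\le\ep_1$. Let $z$ and $f$ be given by (B), and normalize $f(z)=0$. Then $f\le L\ep$ on $u(\Sigma)\cap\overline B_\rho(z)$. On the annulus $\{\ep\le r\le\rho\}$ around $z$, the function
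\[
F=f-\frac\kappa{12}\,r^2+\delta\,\psi(r)
\]
satisfies $\tr_\Pi\nabla^2F\ge\kappa/2$. At the points of $u(\Sigma)$ with $r=\ep$ or $r=\rho$ we have
\[
F\le L\ep-\eta<-\eta/2 .
\]
The connected set $u(\Sigma)$ meets $\overline B_\ep(z)$ and is not contained in $B_\rho(z)$. It therefore contains a point with $r=s$, and at that point
\[
F\ge-Ls-\frac{\kappa s^2}{12}-\frac\eta4\ge-\frac\eta2 .
\]
Hence $F\circ u$ has a local maximum at a point where $\ep<r<\rho$. Such a point is interior to $\Sigma$. This contradicts the strict 2-convexity of $F$.\hfill$\Box$

\subsection{Barriers on Non-Solvable Aspherical Manifolds.}

We use the geometrization theorem in the following form (see \cite{AFW}, chapter 1). A closed orientable aspherical three-manifold that is not solvable is of one of two kinds.
\begin{itemize}
\item[a)] It is modelled on $\HH^3$, $\HH^2\times\R$ or $\wt{SL}_2$.
\item[b)] It is cut by a non-empty finite system of disjoint incompressible tori and one-sided Klein bottles into pieces that carry complete finite volume $\HH^3$ or $\HH^2\times\R$ structures. The latter pieces are Seifert fibred over cusped hyperbolic orbifolds.
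\end{itemize}

\begin{Lm}\label{lm-geom}
Let $(N,h)$ be a manifold of kind a) with its locally homogeneous metric, or a closed hyperbolic four-manifold. Then $(N,h,Z)$ has barriers for every finite $Z$.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-geom}.} In hyperbolic space let $b$ be a Busemann function, so that $\nabla^2e^b=e^bh$, and put $\Lambda=1$. In the other two cases $\wt N\to\HH^2$ is a Riemannian submersion with geodesic fibres, and we let $b$ be the pull-back of a Busemann function. Then $|\nabla b|=1$, $\Delta b=1$, and $|\nabla^2b|\le\Lambda$ for some $\Lambda$. In all cases, using lemma~\ref{lm-exp} in the last two,
\[
\tr_\Pi\nabla^2e^{\Lambda b}\ge\Lambda e^{\Lambda b}.
\]
The maximum of $b\circ u$ is thus attained on $\partial\Sigma$, at a point mapped into some $\overline B_\ep(z)$. The function $f=e^{\Lambda(b-b(z))}$ satisfies (B), with $L=\Lambda e^{\Lambda\rho}$ and $\kappa=\Lambda e^{-\Lambda\rho}$.\hfill$\Box$

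\medskip

For kind b) we flatten the cusps as in Leeb's work \cite{Le}. The manifold need not admit a metric of non-positive curvature, because the flat boundary tori cannot always be matched. For our purpose it is enough to match their areas.

\begin{Lm}\label{lm-jsj}
Let $N$ be of kind b) and let $p\ge0$. There are a metric $h$ and a set $Z$ of $p$ points such that $(N,h,Z)$ has barriers.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-jsj}.}

\smallskip

\noindent{\bf Step 1. The metric.} The cusps of the pieces have metrics
\[
dt^2+e^{-2t}(dx_1^2+dx_2^2)\qquad\mbox{or}\qquad dt^2+e^{-2t}dx_1^2+dx_2^2 .
\]
Far out in each cusp, replace $e^{-t}$ by a smooth positive convex function that is eventually constant. The sectional curvature remains non-positive, and a Seifert piece remains locally the product of a surface with $\R$. The final constant can be any sufficiently small positive number. After truncation, we may thus assume that all the pieces are products near their boundaries, and that all their flat boundary tori have the same area.

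A neighbourhood of a one-sided Klein bottle is a twisted interval bundle. We give it a flat metric with totally geodesic boundary of that same area.

The gluing maps are isotopic to affine maps. Between two tori that are to be glued we insert a collar
\[
\big(T^2\times[0,1],\ dt^2+g_t\big).
\]
Here $g_t$ is a path of translation invariant metrics of constant area joining the two given ones, and independent of $t$ near the endpoints. This defines a smooth metric $h$ on $N$. We choose $Z$ and $\rho$ so that $\overline B_{2\rho}(Z)$ lies in the interior of the region where the geometric metrics were not changed.

\smallskip

\noindent{\bf Step 2. Distance from a wall.} Call {\it walls} the lifts to $\wt N$ of the boundary tori of the pieces, the collars and the twisted interval bundles. They are disjoint, properly embedded, separating planes. They cut $\wt N$ into closed {\it blocks}, and the dual graph is a tree. Let $E$ be a block, $W$ one of its walls, and $b$ the distance from $W$ in $E$. We claim that $b$ is smooth, that each level set of $b$ is contained in a surface diffeomorphic to $\R^2$ (in an extension of $E$), and that
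\begin{equation}\label{wall}
|\nabla b|=1,\qquad|\nabla^2b|\le\Lambda,\qquad\Delta b\ge0,\qquad\Delta b\ge\tanh\rho\ \mbox{ on }E\cap\overline B_\rho(\wt Z),
\end{equation}
with $\Lambda$ independent of $E$ and $W$.

If $E$ covers a collar or a twisted interval bundle, it is a slab foliated by equidistant minimal planes, and it does not meet $\overline B_\rho(\wt Z)$. The claim is then clear.

Otherwise, attaching flat half-spaces to the walls makes $E$ a convex subset of a Hadamard manifold of bounded curvature, in which $W$ is complete and totally geodesic. The normal exponential map of $W$ is a diffeomorphism, and Riccati comparison gives $0\le\nabla^2b\le\Lambda$. On $E\cap\overline B_{2\rho}(\wt Z)$ we have $\operatorname{Ric}(\nabla b,\nabla b)\le-1$. In the Seifert case this holds because $W$ is vertical, so that $\nabla b$ is horizontal. Hence $y=\Delta b\ge0$ satisfies
\[
y'=-\tr\big((\nabla^2b)^2\big)-\operatorname{Ric}(\nabla b,\nabla b)\ge1-y^2
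\]
on the last segment of length $\rho$ of a normal geodesic from $W$ to a point of $\overline B_\rho(\wt Z)$. This gives the last inequality of (\ref{wall}).

\smallskip

\noindent{\bf Step 3. An outermost block.} Let $u$ be as in (B). Its image is not contained in a wall. Indeed the walls avoid $\overline B_\ep(\wt Z)$, so $\Sigma$ would be closed, contrary to (\ref{plane}). The blocks whose interiors meet $u(\Sigma)$ therefore form a non-empty finite subtree.

Let $E$ be a leaf of this subtree, and let $W$ be the wall separating $E$ from the rest of it. If the subtree has a single vertex, let $W$ be any wall of $E$. The surface does not cross the other walls of $E$, so $u^{-1}(E\setminus W)$ is open in $\Sigma$. On this open set, $e^{\Lambda b}\circ u$ is subharmonic by (\ref{wall}) and lemma~\ref{lm-exp}.

The function $b\circ u$ has a positive maximum on the compact set $u^{-1}(E)$. Suppose that this maximum is not attained on $\partial\Sigma$. By the strong maximum principle, the set where it is attained is then open and closed. So $\Sigma$ is closed and is mapped into a level set of $b$, again contrary to (\ref{plane}).

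The maximum is therefore attained at a point mapped into some $\overline B_\ep(z)$. The ball $\overline B_\rho(z)$ lies in $E$. By (\ref{wall}) and lemma~\ref{lm-exp}, the function $f=e^{\Lambda(b-b(z))}$ satisfies (B), with $L=\Lambda e^{\Lambda\rho}$ and $\kappa=\Lambda e^{-\Lambda\rho}\tanh\rho$.\hfill$\Box$

\subsection{The Exact Count.}

\begin{Prop}\label{pr-necks}
Let $(N_i,h_i,Z_i)$ be finitely many triples with barriers, all of dimension three or all of dimension four. Form a connected manifold $(M,g)$ by performing the operations of subsection~\ref{ss-neck} at all the points of the $Z_i$. If $\rho$ and then $\ep$ are chosen small enough, the images of the minimal spheres of $(M,g)$ are exactly the cores of the necks.
\end{Prop}
\noindent{\bf Proof of proposition~\ref{pr-necks}.} Choose $\rho$ and $\ep_1$ so that proposition~\ref{pr-conf} applies to every $N_i$, and take $\ep\le\ep_1/2$. Let $u:S^2\to M$ be a minimal sphere. Suppose that some point $u(x)$ lies in no neck.

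Choose a regular value $\ep'\in(\ep,2\ep)$ of $r\circ u$. Let $\Sigma$ be the component of $u^{-1}(M\setminus\{r<\ep'\})$ containing $x$. It is a compact surface with smooth, possibly empty, boundary. The map $u$ sends it into one of the manifolds $N_i\setminus B_{\ep'}(Z_i)$, where $g=h_i$.

By van Kampen's theorem, the fundamental group of this manifold is $\pi_1(N_i)$, and it injects in $\pi_1(M)$. Since $u|_\Sigma$ extends to $S^2$ as a map into $M$, it is trivial on $\pi_1$. Hence it lifts to $\wt N_i$. The lift is a minimal surface with boundary in $\overline B_{\ep'}(\wt Z_i)$, and it is not contained in $B_\rho(\wt Z_i)$. This contradicts proposition~\ref{pr-conf}.

So $u$ lies in a neck, and lemma~\ref{lm-neck} applies.\hfill$\Box$

\begin{Th}\label{th-main}{\bf[The least number of minimal spheres.]}
Let $M$ be as in (\ref{dec}). If $k+l+m\ge2$ and some $N_i$ is solvable, then $\nn(M)=\infty$. In all other cases
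\[
\nn(M)=k+l+m-1 .
\]
\end{Th}
\noindent{\bf Proof of theorem~\ref{th-main}.} The first assertion follows from theorem~\ref{th-inf}. If $M=N_1$ is solvable, then $\nn(M)=0$ by subsection~\ref{ss-solv}. Assume from now on that no $N_i$ is solvable.

By lemmas~\ref{lm-geom} and~\ref{lm-jsj}, each $N_i$ has barriers with any prescribed number of marked points. We obtain $M$ from the $N_i$ by $k-1+l$ operations of type i) and $m$ operations of type ii). Proposition~\ref{pr-necks} gives $\nn(M)\le k+l+m-1$.

Conversely, let $g$ be any metric on $M$. The theorem of Meeks and Yau \cite{MY} provides minimal spheres $u_1,\dots,u_p$ with disjoint images which generate $\pi_2(M)$ as a $\pi_1(M)$-module. Each is an embedding or a double cover of an embedded projective plane. Replace each projective plane by the boundary of a thin tubular neighbourhood. We get $p$ disjoint embedded spheres that generate $\pi_2(M)$. Cutting along them and capping off with balls produces closed connected manifolds $M_1,\dots,M_q$, with
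\begin{equation}\label{cut}
M=M_1\#\cdots\#M_q\ \#\ (p-q+1)(S^2\times S^1).
\end{equation}

We claim that $\pi_2(M_j)=0$ for every $j$. Join the caps of $M_j$ by arcs to form a contractible complex. The inclusion of the punctured $M_j$ in $M_j$ extends to a map $M\to M_j$ that sends the rest of $M$ into this complex. This map kills our generators of $\pi_2(M)$. It is also onto on $\pi_2$, because a sphere in $M_j$ can be pushed off the caps. This proves the claim.

By the Poincar\'e conjecture each $M_j$ is therefore irreducible. Uniqueness of the prime decomposition \cite{Mi}, applied to (\ref{dec}) and (\ref{cut}), gives $q\ge k+m$ and $p-q+1=l$. Thus $\nn(M,g)\ge p\ge k+l+m-1$.\hfill$\Box$

\subsection{Comments and Extensions.}

\subsubsection{An open set of metrics.}

Finiteness is not caused by a degeneracy of the metrics that we constructed.

\begin{Th}\label{th-open}
Let $M$ be as in (\ref{dec}), with every $N_i$ of kind a). The metrics $g'$ with $\nn(M,g')=k+l+m-1$ contain a non-empty $C^\infty$-open set.
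\end{Th}
\noindent{\bf Proof of theorem~\ref{th-open}.} Let $g$ be the metric of proposition~\ref{pr-necks}, and let $g'$ be close to $g$. The proof that a minimal sphere lies in a neck used the maximum principle only on $M\setminus\{r<\ep\}$. It was applied only to the functions $e^{\Lambda b}$ of lemma~\ref{lm-geom} and $F$ of proposition~\ref{pr-conf}. For each of these, the first and second derivatives on that region are bounded by a fixed multiple of our lower bound for $\tr_\Pi\nabla^2$. They therefore remain strictly 2-convex for all $g'$ in one neighbourhood of $g$. So every $g'$-minimal sphere $u$ lies in a neck.

Passing to a double cover for type ii), we may assume that the neck is of type i). Near the core the metric $g$ is $dt^2+a^2(1+t^2)g_{S^2}$, so that $\Delta t=2t/(1+t^2)$. The Jacobi operator of the core is $\Delta-2$, which is invertible. By the implicit function theorem, the core persists as an embedded $g'$-minimal sphere $S'$.

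The signed $g'$-distance $t'$ from $S'$ is smoothly close to $t$. There is thus $\tau>0$, independent of $g'$ near $g$, such that $\partial_{t'}\Delta_{g'}t'\ge1$ on $\{|t|\le2\tau\}$. Since $\Delta_{g'}t'=0$ on $S'$, the function $\Delta_{g'}t'$ has the sign of $t'$ on $\{|t|\le\tau\}$.

For $g'$ close enough to $g$, the function $t^2$ is still strictly convex on the part of the neck where $|t|\ge\tau$. So $u$ lies in $\{|t|<\tau\}$. Lemma~\ref{lm-exp}, applied to $b=\pm t'$, shows that $t'\circ u$ has neither a positive maximum nor a negative minimum. Hence the image of $u$ is $S'$.

Each neck therefore contains at most one image. The reverse inequality is theorem~\ref{th-main}.\hfill$\Box$

\subsubsection{Dimension four.}

\begin{Th}\label{th-four}
Let $N$ be a closed oriented hyperbolic four-manifold and let $m\ge1$. Then $N\,\#\,m\,{\mathbb C}P^2$ has a metric with exactly $m$ minimal spheres.
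\end{Th}
\noindent{\bf Proof of theorem~\ref{th-four}.} Apply lemma~\ref{lm-geom} and proposition~\ref{pr-necks}, with $m$ operations of type iii).\hfill$\Box$

\medskip

Thus the Sacks--Uhlenbeck theorem cannot be improved to give two spheres, in dimension three or in dimension four. In particular, the two minimal surfaces of \cite{HC} cannot both be required to be spheres, even when $\pi_2\ne0$.

\subsubsection{The remaining three-manifolds.}

Theorems~\ref{th-inf} and~\ref{th-main} leave out the closed orientable three-manifolds that have no solvable summand and that either have no aspherical summand, or have a prime summand with finite fundamental group of order at least three. Our arguments do not decide these cases. The barriers of section IV need the pieces left after removing the necks to have non-compact universal covers.

\begin{Con}
Is $\nn(M)=\infty$ for all of these manifolds, and in particular for $M=S^3$?
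\end{Con}

\appendix
\section{Appendix}

The following standard fact is a consequence of unique continuation (compare \cite{GOR}). We include a proof.

\begin{Lm}\label{lm-image}
Let $X$ be a closed Riemannian manifold, and let $u,v:S^2\to\wt X$ be minimal spheres whose projections to $X$ have the same image. Then the images of $u$ and $v$ differ by a deck transformation.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-image}.} Choose a closed disc on which $u$ is an embedding. Its image is covered by the translates of $v(S^2)$. Each translate is a union of finitely many points and countably many compact embedded discs. By Baire's theorem, after replacing $v$ by a translate, the maps $u$ and $v$ parametrize a common open piece of embedded surface.

Let $E\subset S^2$ consist of the branch points of $u$ and of the points that $u$ sends to branch values of $v$. This set is finite, since a minimal sphere has finite fibres. Let $\Omega$ be the set of $x\in S^2\setminus E$ for which there is $y\in S^2$ such that $u$ near $x$ and $v$ near $y$ parametrize the same germ of surface. It is open and non-empty.

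Suppose that $x_j\in\Omega$ converge to $x\notin E$. We may assume that the corresponding points $y_j$ converge to some $y$. Then $v(y)=u(x)$, so $y$ is not a branch point of $v$. The tangent planes of the two surfaces agree there. Near $x$ and $y$, the surfaces are therefore graphs over a common disc of two solutions of the minimal surface system, and these solutions agree on an open set. Their difference $w$ satisfies
\[
|a^{ij}\partial_i\partial_jw|\le C\,(|w|+|\nabla w|),
\]
with smooth scalar elliptic coefficients $a^{ij}$. By Aronszajn's theorem \cite{Ar}, $w=0$. Hence $x\in\Omega$.

Since $S^2\setminus E$ is connected, it equals $\Omega$, and $u(S^2)\subset v(S^2)$. Exchanging the roles of $u$ and $v$ gives equality.\hfill$\Box$

\end{document}
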